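\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[4]
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diver}{div}
\begin{document}
\title{Sharp Conditions for the Uniqueness of Positive Bounded Solutions of Semilinear Dirichlet Problems in Epigraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask for which positive reactions $f$ the Dirichlet problem for $-\Delta u=f(u)$ has a unique positive bounded solution in all epigraphs of $\R^d$. For $d=2$ this holds for every $f$, however degenerate, and the boundary need only be continuous. For $d=3$ it holds if and only if $f(s)/s$ is nonincreasing. For $d\ge4$ and real analytic $f$, it holds if and only if $f(s)/s$ is nonincreasing and the first nonlinear term of $f$ at zero has degree at most $(d+1)/(d-3)$. Thus the logistic equation has this property exactly when $d\le7$. All our counterexamples are uniformly smooth and carry a continuum of solutions.
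\end{abstract}

\section{Introduction}

This paper is concerned with the Dirichlet problem
\begin{equation}\label{main}
 \begin{cases}
 -\Delta u=f(u)&\text{in }\Omega,\\
 u=0&\text{on }\partial\Omega,
 \end{cases}
\end{equation}
posed in an epigraph
\[
 \Omega=\{x=(x',y)\in\R^{d-1}\times\R:y>\varphi(x')\},\qquad \varphi\in C(\R^{d-1}),\quad d\ge2.
\]
Our standing assumption on the reaction is
\begin{equation}\label{reaction}
 \begin{gathered}
 f\text{ is locally Lipschitz on }[0,\infty),\qquad f(0)=f(1)=0,\\
 f>0\text{ on }(0,1),\qquad f<0\text{ on }(1,\infty),
 \end{gathered}
\end{equation}
and we write $q(s):=f(s)/s$ for $0<s\le1$. The positive reactions of Berestycki and Graham \cite{BG2026} satisfy in addition $f\in C^{1,\gamma}$ and $f'(0)>0>f'(1)$.

By a \emph{solution} of \eqref{main} we mean a positive bounded one in $C^2(\Omega)\cap C(\overline\Omega)$. Solutions are the equilibria of a population whose density obeys $\partial_tU=\Delta U+f(U)$ in a habitat with a lethal boundary. We call $\Omega$ \emph{regular} if all its boundary points are regular for the Laplacian. This is automatic if $d=2$ or if $\varphi$ is locally Lipschitz. It is also necessary for existence, because a solution is a barrier. We call $\Omega$ \emph{uniformly smooth} if, in suitable orthonormal coordinates at each boundary point, $\partial\Omega$ is locally a graph over a ball of fixed radius, with uniform $C^k$ bounds for every $k$. Such domains are uniformly $C^{2,\gamma}$, as required in \cite{BG2026,Ji}.

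For reactions with $q$ strictly decreasing, uniqueness in bounded domains is classical \cite{BO}, and it was extended in \cite{BG2025} to unbounded domains under a spectral condition. Rossi and Tough \cite{RT} recently proved uniqueness in every domain of $\R^d$ when $q(s_1)-q(s_2)\ge c(s_2-s_1)^{p-1}$ for $s_1<s_2$ and $(d-2)(p-1)\le4$. They showed that this range is sharp for equations with a Hardy-type potential, and for $f(s)=s-s^2$ and $d\ge7$ they found a domain with several solutions.

For general positive reactions, uniqueness was proved by Berestycki, Caffarelli and Nirenberg \cite{BCN} in uniformly Lipschitz epigraphs, and by Berestycki and Graham \cite{BG2026} in asymptotically uniformly Lipschitz ones. We refer to \cite{EL,BFS} for monotonicity results and to \cite{BGW} for bistable reactions. Open Question~2 of \cite{BG2026} asks whether uniqueness holds in all epigraphs. The closest work to ours is that of Ji \cite{Ji}, who considered uniformly $C^{2,\gamma}$ epigraphs and $f\in C^{1,\gamma}$ with $f'(1)<0$. Ji proved uniqueness for $d=2$ provided $f(s)\ge cs^2$ near zero. For $d\ge3$, Ji constructed an epigraph with two solutions when $q$ is concave and somewhere larger than $f'(0)$, and also for certain reactions with a prescribed germ at zero. This leaves the following problem:

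\emph{For which pairs $(d,f)$ does uniqueness hold in all epigraphs of $\R^d$?}

Our first theorem solves it in dimensions two and three.

\begin{thm}\label{thm1}
Let $f$ satisfy \eqref{reaction}.
\begin{enumerate}
\item[(i)] If $d=2$, then \eqref{main} has exactly one solution in every epigraph.
\item[(ii)] If $d=3$ and $q$ is nonincreasing, then \eqref{main} has exactly one solution in every regular epigraph.
\item[(iii)] If $d\ge3$ and $q$ fails to be nonincreasing, then \eqref{main} has a continuum of solutions in some uniformly smooth epigraph.
\end{enumerate}
\end{thm}

Part (i) removes from \cite[Theorem~1(i)]{Ji} the lower bound at $0$, the nondegeneracy at $1$ and the smoothness of the boundary. Part (iii) extends \cite[Theorem~1(ii)]{Ji} to a class of reactions which, by (ii), cannot be enlarged when $d=3$. In (ii) the reaction may be linear near zero, in which case uniqueness fails in suitable balls.

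In higher dimensions a critical exponent appears.

\begin{thm}\label{thm2}
Let $f$ satisfy \eqref{reaction}, let $d\ge4$ and set $p_d:=\frac{d+1}{d-3}$.
\begin{enumerate}
\item[(i)] If $q$ is strictly decreasing and $f(s)=\mu s-As^p+o(s^p)$ as $s\to0$, with $A>0$ and $1<p\le p_d$, then \eqref{main} has exactly one solution in every regular epigraph.
\item[(ii)] If $f(s)=\mu s+O(s^p)$ as $s\to0$, with $\mu\ge0$ and $p>p_d$, then \eqref{main} has a continuum of solutions in some uniformly smooth epigraph.
\end{enumerate}
\end{thm}

If $f$ is real analytic, then $q$ is constant on no interval, and the two theorems give a complete classification.

\begin{cor}
Let $f$ satisfy \eqref{reaction} and be real analytic on $[0,1]$, and let $p\ge2$ be the least integer with $f^{(p)}(0)\ne0$. Uniqueness holds in all epigraphs of $\R^d$ if and only if either $d=2$, or $q$ is nonincreasing and $(d-3)(p-1)\le4$.
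\end{cor}

Compared with the threshold of \cite{RT}, epigraphs gain exactly one dimension. For $f(s)=s(1-s)$ the condition is $d\le7$. For $f(s)=s(s+a)(1-s)$ it is $d=2$ if $0\le a<1$, $d\le5$ if $a=1$, and $d\le7$ if $a>1$. For $d\ge4$ we do not classify the nonanalytic reactions with $q$ nonincreasing that fall outside Theorem~\ref{thm2}.

Our uniqueness proofs rest on the multiplier $\partial_yu$, whose use in epigraphs goes back to \cite{EL}. In the plane we first use it to exclude solutions that are small far from the boundary. We then compare two extremal solutions. That step follows \cite{Ji}, from which we take the horizontal flux, the translation to maxima of $\varphi$ and a touching argument; interior identities replace the gradient bound and the Hopf lemma used there. For $d\ge3$ we apply the multiplier to a monotone envelope of the quotient of two solutions. This gives a Caccioppoli inequality that sees only $d-1$ dimensions.

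Our counterexamples are close to cylinders over perforated domains, in which the holes imitate a potential as in \cite{CM}. For Theorem~\ref{thm1}(iii) we tune the holes so that two periodic states have the same energy, and we preserve each state by a density estimate in the spirit of \cite{CC}. For Theorem~\ref{thm2}(ii) the holes imitate a Hardy potential. That mechanism is due to \cite{RT}, where it is realized by a random domain; we use a nodal domain of an explicit solution of the Helmholtz equation.

Section~\ref{sec2} contains the proof of Theorem~\ref{thm1}(i). Theorems~\ref{thm1}(ii) and~\ref{thm2}(i) are proved in Section~\ref{sec3}, and the counterexamples are built in Section~\ref{sec4}.

\section{Uniqueness for \texorpdfstring{$d=2$}{d=2}}\label{sec2}

In this section we construct two extremal solutions, in any dimension, and then prove Theorem~\ref{thm1}(i).

Solutions are extended by zero outside $\Omega$, and we write $w^t:=w(\cdot+te_d)$. If $u$ is a solution, evaluating the equation at a maximum of $u-\varepsilon\sqrt{1+|x|^2}$ and letting $\varepsilon\to0$ gives $f(\sup u)\ge0$. Hence $0<u<1$ in $\Omega$, and from now on we redefine $f$ to be zero outside $[0,1]$. Set
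\[
 F(s):=\int_0^sf,\qquad E(w;G):=\int_G\Bigl(\tfrac12|\nabla w|^2-F(w)\Bigr).
\]

We use Kato's inequality \cite{BP} in the following form: if $-\Delta w_i\ge g_i\in L^1_{\rm loc}$, then $-\Delta\min\{w_1,w_2\}\ge g_1\one_{\{w_1\le w_2\}}+g_2\one_{\{w_1>w_2\}}$. Suppose that $D$ is open, that $0\le w\in C(\R^d)\cap C^2(D)$ vanishes outside $D$, and that $g:=-\Delta w$ is bounded in $D$. Put $g=0$ outside $D$. Testing with $\eta(w-\varepsilon)_+$ and letting $\varepsilon\to0$ shows that $w\in H^1_{\rm loc}(\R^d)$ and
\begin{equation}\label{energy}
 \int\eta|\nabla w|^2=\int\eta gw+\frac12\int w^2\Delta\eta\qquad\text{for }\eta\in C_c^\infty(\R^d).
\end{equation}
Kato's inequality for $(w-\varepsilon)_+$ shows that
\begin{equation}\label{nu}
 \nu_w:=\Delta w+g\quad\text{is a nonnegative measure carried by }\partial D.
\end{equation}

An \emph{upper solution} is a function $w\in H^1_{\rm loc}(\Omega)$ with $0\le w\le1$ and $-\Delta w\ge f(w)$. For a \emph{lower solution} we reverse the differential inequality and require that $w\to0$ at each point of $\partial\Omega$. We call a solution \emph{saturated} if $u(x)\to1$ as $\dist(x,\Omega^c)\to\infty$. The next statement is a variant of \cite[Proposition~2.2]{Ji}.

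\begin{prop}\label{extremal}
In a regular epigraph there are saturated solutions $\underline u\le\overline u$ with $\partial_y\underline u,\partial_y\overline u>0$ in $\Omega$, and the following hold.
\begin{enumerate}
\item[(a)] Every lower solution, and in particular every solution, lies below $\overline u$.
\item[(b)] Every saturated solution lies above $\underline u$. So does every upper solution that equals $1$ on arbitrarily large balls of $\Omega$.
\item[(c)] If a solution $u$ is not saturated, then $E(\psi;B)\ge0$ for each ball $B\Subset\Omega$ and each $\psi\in H_0^1(B)$ with $0\le\psi\le u$.
\end{enumerate}
\end{prop}

\begin{proof}
Call a \emph{bump} the zero extension of a positive solution of the Dirichlet problem in a ball; its maximum is less than $1$. Let $z$ be a solution or the constant $1$. A minimizer of $E(\cdot;B)$ on $\{\psi\in H^1_0(B):0\le\psi\le z\}$ solves the equation \cite[Chapter~I, Theorem~2.4]{St}, so it is a bump if its energy is negative. Taking $z=1$ and $B$ large, we see that bumps exist.

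Suppose that a solution $u$ lies above a bump supported in $\Omega$. The translations that keep the support in $\Omega$ form a connected set, so by the strong maximum principle $u$ lies above all these translates. If $\dist(x_n,\Omega^c)\to\infty$, any limit $U$ of $u(x_n+\cdot)$ is therefore an entire solution with $\inf U>0$. The penalization used above gives $f(\inf U)\le0$, so $U\equiv1$. Thus $u$ is saturated, which proves (c).

Let $L$ exceed the Lipschitz constant of $f$, and let $Tw$ be the bounded solution of $(-\Delta+L)Tw=Lw+f(w)$ vanishing continuously on $\partial\Omega$. The map $T$ preserves order, raises lower solutions and lowers upper solutions. Fix a bump $w_0$ supported in $\Omega$, and set $\underline u:=\lim T^nw_0$ and $\overline u:=\lim T^n1$. These are saturated solutions, and (a) holds. A saturated solution lies above a translate of $w_0$, hence above $w_0$, hence above $\underline u$. In particular $\underline u$ does not depend on the position of $w_0$, and (b) follows. For $t>0$, the function $\underline u^t$ is an upper solution above $w_0$, and $\overline u^{-t}$ is a lower solution. So $\underline u$ and $\overline u$ are nondecreasing in $y$, and the strong maximum principle makes their $y$-derivatives positive.
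\end{proof}

For the rest of this section $d=2$, and points are written $z=(x,y)$. The downward ray from a point $z_0\in\partial\Omega$ lies in $\Omega^c$. Hence every solution satisfies $u\le W(\cdot-z_0)$ in $B_1(z_0)$, where $-\Delta W=\max f$ in the unit disc slit along its downward radius and $W=|z|$ on the boundary. Since $W(z)\to0$ as $z\to0$, interior estimates show that $u$ is uniformly continuous on $\R^2$.

Consequently any sequence $u(z_n+\cdot)$ has a subsequence converging locally uniformly to some $u_\infty$. Call an open set \emph{admissible} if each of its compact subsets lies in $\Omega-z_n$ for large $n$. On such a set the convergence holds in $C^2_{\rm loc}$ and $u_\infty$ solves the equation. The set $\{u_\infty>0\}$ and its upward translates are admissible. By the strong maximum principle, each component $D$ of $\{u_\infty>0\}$ therefore satisfies
\begin{equation}\label{upward}
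 D+te_2\subset D\qquad\text{for all }t>0.
\end{equation}
If $D=I\times\R$ with $I\ne\R$, a quadratic barrier and interior estimates give a constant $M=M(f)$ such that
\begin{equation}\label{strip}
 u_\infty\le M\dist(x,\partial I),\qquad|\nabla u_\infty|\le M\qquad\text{in }D.
\end{equation}

\begin{lem}\label{force}
Let $D\subset\R^2$ be an open set satisfying \eqref{upward}. Let $w\in C(\R^2)$ vanish outside $D$, with $0<w\le1$ and $-\Delta w=f(w)$ in $D$. Set
\[
 S_w:=w_y\nabla w+\bigl(F(w)-\tfrac12|\nabla w|^2\bigr)e_2 .
\]
Then $\diver S_w$ is a nonnegative measure carried by $\partial D$. If it vanishes, then $D$ is invariant under all vertical translations.
\end{lem}

\begin{proof}
Let $\psi$ be any function as in \eqref{nu}, with $-\Delta\psi=g$ in $D$, and let $\eta\in C_c^\infty(\R^2)$. For $t>0$ we have $\psi^{-t}=0$ on $\partial D$. Testing $\nu_\psi$ with $\eta(\psi^t-\psi^{-t})$ thus gives
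\[
 \int\eta\psi^t\,d\nu_\psi=\int(\psi^t-\psi^{-t})(\eta g-\nabla\psi\cdot\nabla\eta)+\int(\eta^t-\eta)\nabla\psi\cdot\nabla\psi^t,
\]
and so
\begin{equation}\label{Lambda}
 \Lambda_\psi(\eta):=\lim_{t\searrow0}\frac1{2t}\int\eta\psi^t\,d\nu_\psi
 =\int\Bigl(\eta g\psi_y-\psi_y\nabla\psi\cdot\nabla\eta+\tfrac12\eta_y|\nabla\psi|^2\Bigr).
\end{equation}
Hence $\Lambda_\psi$ is a nonnegative measure on $\partial D$, and $\Lambda_w=\diver S_w$.

Assume that $\Lambda_w=0$. Given $0\le h\in C_c^\infty(D)$, let $\psi=R_Dh\in H_0^1(D)$ solve $-\Delta\psi+\psi=h$. Since $-\Delta w+w\ge w$, we have $0\le\psi\le Cw$. By \eqref{nu} applied to $Cw-\psi$, also $\nu_\psi\le C\nu_w$. Thus $\Lambda_\psi\le C^2\Lambda_w=0$, and letting $\eta\to1$ in \eqref{Lambda} gives $\int h\,\partial_yR_Dh=0$. This applies equally to $h^{-t}$ for $t>0$. As $R_D$ is symmetric, the quantity
\[
 \int h^{-t}R_Dh^{-t}=\max_{\phi\in H_0^1(D-te_2)}\Bigl(2\int h\phi-\norm{\phi}_{H^1}^2\Bigr)
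\]
is therefore independent of $t\ge0$. The maximizer is unique and $D\subset D-te_2$, so $R_{D-te_2}h=R_Dh$. If $h(z)>0$, the left side is positive near $z-te_2$, since the segment from this point to $z$ lies in $D-te_2$. Hence $z-te_2\in D$.
\end{proof}

\begin{lem}\label{saturated}
If $d=2$, every solution of \eqref{main} is saturated.
\end{lem}

\begin{proof}
Suppose that $u$ is not. If $\dist(z_n,\Omega^c)\to\infty$, any limit of $u(z_n+\cdot)$ is bounded and superharmonic in $\R^2$, so it is the constant $0$ or $1$. Proposition~\ref{extremal}(c) excludes $1$, and therefore
\begin{equation}\label{decay}
 u(z)\to0\qquad\text{as }\dist(z,\Omega^c)\to\infty.
\end{equation}
Let $B_{3r}(z)\subset\Omega$, and let $\xi$ be a cutoff between $B_r(z)$ and $B_{2r}(z)$. Testing $-\Delta u\ge0$ with $\xi^2(1-u)$ gives $\int\xi^2|\nabla u|^2\le C$, and Proposition~\ref{extremal}(c) then gives $\int F(\xi u)\le C$. Together with \eqref{energy}, this shows that
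\begin{equation}\label{Sbound}
 \int_{B_r(z)}|S_u|\le C\qquad\text{if }B_{3r}(z)\subset\Omega\text{ or }r\le2.
\end{equation}

If $\varphi$ is unbounded above on both half-lines, all components of $\Omega\cap\{y<a\}$ are bounded, for every $a$. As observed in \cite{Ji}, moving planes then give $u_y\ge0$; the version of the method in \cite{BN} requires no boundary regularity. This contradicts \eqref{decay}. After a reflection, we may thus assume that $\varphi$ is bounded above on $(-\infty,0]$.

We first choose boundary points $z_n^\pm=(x_n^\pm,\varphi(x_n^\pm))$ with $x_n^\pm\to\pm\infty$ which are vertices of sectors in $\Omega$. Put $V_\pm:=\{y>\pm x>0\}$ and $V_\pm':=V_\pm\cap\{2|x|\le y\le3|x|\}$. Let $x_n^-$ maximize $\varphi(x)+x$ on $(-\infty,-n]$, so that $z_n^-+V_-\subset\Omega$. If $\varphi$ is bounded above on $\R$, the symmetric choice gives $z_n^++V_+\subset\Omega$. Otherwise choose $x_n^+\to\infty$ with $\varphi\le\varphi(x_n^+)$ on $(-\infty,x_n^+]$, so that $z_n^++V_-\subset\Omega$.

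We next estimate the flux of $S_u$ across these sectors. Let $z_n=(x_n,\varphi(x_n))$ be either sequence, let $V,V'$ be its sectors, and put $u_n:=u(z_n+\cdot)$. On the plane slit along $\{0\}\times(-\infty,0]$, take a smooth function $0\le\Theta\le1$, homogeneous of degree zero, equal to $1$ to the left of $V'$ and to $0$ to the right. For $0<\rho\le1$, multiply $\Theta$ by a cutoff equal to $0$ in $B_\rho$ and to $1$ outside $B_{2\rho}$, and translate the result by $z_n$. The function $\vartheta_n$ so obtained is smooth near $\overline\Omega$. On $\partial\Omega$ it equals $1$ for $x<x_n-2$ and $0$ for $x\ge x_n$. Moreover,
\[
 \int|S_u||\nabla\vartheta_n|\le CA_n(\rho),\qquad
 A_n(\rho):=\frac1\rho\int_{B_{2\rho}}|S_{u_n}|+\int_{V'\setminus B_\rho}\frac{|S_{u_n}|}{|z|}.
\]
By \eqref{Sbound} and a dyadic covering, the part of the last integral over $|z|>R$ is at most $C/R$. In particular $A_n(1)\le C$.

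The difference $\eta:=\vartheta_n^+-\vartheta_n^-$ is nonnegative on $\partial\Omega$. Outside a bounded set, $\overline\Omega\cap\supp\eta$ lies within bounded distance of $V_-'$ or, when $\varphi$ is bounded above, of $\{y\ge2|x|\}$. There $\dist(z,\Omega^c)\ge c|z|$, so by \eqref{Sbound} cutting $\eta$ off at radius $R$ changes $\int S_u\cdot\nabla\eta$ by $O(1/R)$. Hence the measure $\Lambda:=\diver S_u$ satisfies
\begin{equation}\label{mass}
 \Lambda(\{x_n^-+2<x<x_n^+-2\})\le C\bigl(A_n^-(\rho)+A_n^+(\rho)\bigr).
\end{equation}
Taking $\rho=1$ shows that $\Lambda$ is finite.

We finally show that $\Lambda=0$. Along a subsequence, $u_n\to u_\infty$ for both choices of sign. Identity \eqref{energy} holds for $u_n$ and for $u_\infty$, so the convergence is strong in $H^1_{\rm loc}$ and $S_{u_n}\to S_{u_\infty}$ in $L^1_{\rm loc}$. Since $\Lambda$ is finite and $|z_n|\to\infty$, we get $\diver S_{u_\infty}=0$. By Lemma~\ref{force}, $\{u_\infty>0\}=O\times\R$ for an open set $O$, and $0\notin O$. If $u_\infty\not\equiv0$ in $V$, then $u_\infty>0$ in $V$, and a component of $O\times\R$ is a half-plane. A positive solution in a half-plane, with $f$ Lipschitz and $f(0)\ge0$, increases with the distance to the boundary \cite{BCNhalf,DS}. This contradicts \eqref{decay}. So $u_\infty=0$ in $V$, while $|S_{u_\infty}|\le C$ a.e.\ by \eqref{strip}. It follows that $\limsup_nA_n^\pm(\rho)\le C\rho$, and \eqref{mass} gives $\Lambda=0$. By Lemma~\ref{force}, $\Omega$ is invariant under vertical translations, which is absurd.
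\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}(i)]
By Proposition~\ref{extremal} and Lemma~\ref{saturated}, it suffices to show that $u:=\underline u$ and $v:=\overline u$ coincide. For $w\in\{u,v\}$ and $(x,s)\in\Pi:=\R\times(0,1)$, define $h_w$ and $P_w$ by
\[
 w(x,h_w(x,s))=s,\qquad P_w(x,s):=\nabla w(x,h_w(x,s)).
\]
Locally uniformly in $x$, we have $h_w\to\varphi$ as $s\to0$ and $P_w\to0$ as $s\to1$. The chain rule gives
\begin{equation}\label{hodograph}
 \nabla h_w=\frac{(-P_{w,1},1)}{P_{w,2}},\qquad \partial_xP_{w,1}+\tfrac12\partial_s|P_w|^2=-f(s).
\end{equation}

We first derive two integral bounds. Testing \eqref{hodograph} with $\chi(x)^2(s-\varepsilon)_+$, where $\chi\in C_c^\infty(\R)$, yields
\[
 \frac12\int_{\{s>\varepsilon\}}\chi^2|P_w|^2\le C\int_\R\chi^2+2\int_{\{s>\varepsilon\}}|\chi\chi'||P_w|.
\]
Therefore
\begin{equation}\label{L2}
 \sup_{a\in\R}\int_{a-1}^{a+1}\int_0^1|P_w|^2\,ds\,dx<\infty.
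\end{equation}
Set $k:=h_u-h_v\ge0$, $\kappa:=k/(1+k)$ and $X:=\bigl(P_{v,1}-P_{u,1},\frac12(|P_v|^2-|P_u|^2)\bigr)$. By \eqref{hodograph}, $\diver X=0$ and
\[
 \mathcal D:=X\cdot\nabla\kappa=\frac{|P_v-P_u|^2}{2(1+k)^2}\Bigl(\frac1{P_{u,2}}+\frac1{P_{v,2}}\Bigr)\ge0 .
\]
Test $\diver X=0$ with $\chi(x)(\kappa-\varepsilon)_+$, which vanishes near $s=0$, and let $\varepsilon\to0$. We find that $J(x):=\int_0^1\kappa X_1\,ds$ satisfies $J'=\int_0^1\mathcal D\,ds$ in the sense of distributions. So $J$ is nondecreasing, and by \eqref{L2} it is bounded. Thus
\begin{equation}\label{dissipation}
 \int_\Pi\mathcal D=J(+\infty)-J(-\infty)<\infty.
\end{equation}

Let $x_n$ maximize $\varphi$ on $[n,2n]$. We claim that
\begin{equation}\label{claim}
 (P_v-P_u)(x_n+\xi,s)\to0\qquad\text{whenever }M|\xi|<s<1.
\end{equation}
Put $z_n:=(x_n+\xi,h_u(x_n+\xi,s))$. Take a subsequence along which $u(z_n+\cdot)\to u_\infty$ and $v(z_n+\cdot)\to v_\infty$, and let $D$ be the component of $\{v_\infty>0\}$ containing $0$. Since $u_\infty(0)=s$, we have $0<u_\infty\le v_\infty$ in $D$. We show that $u_\infty=v_\infty$ in $D$.

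Suppose first that $D$ is not vertically invariant. By \eqref{upward}, some line $\{x=x_*\}$ meets $D$ in a half-line, at whose endpoint both limits vanish. Hence both have positive $y$-derivative in $D$. For small $s'>0$, the analogues $k_\infty,P_{u_\infty},P_{v_\infty}$ of $k,P_u,P_v$ are defined near $(x_*,s')$, and they are uniform limits there of the translates of $k,P_u,P_v$. By \eqref{dissipation}, $P_{u_\infty}=P_{v_\infty}$ near $(x_*,s')$. So $k_\infty(x_*,s')$ is constant for small $s'$. It tends to zero with $s'$, and hence vanishes. Thus $u_\infty$ touches $v_\infty$ in $D$, and the two coincide in $D$.

Suppose now that $D=I\times\R$. If $I$ is bounded, \eqref{strip} and $s>M|\xi|$ give $-\xi\in I$. Since $D$ is admissible, $h_u(x_n+\xi,s)-\varphi(x_n)\to\infty$. But $\varphi\le\varphi(x_n)$ on an interval of length $n/2$ with endpoint $x_n$. Along a subsequence, a half-plane bounded by $\{x=-\xi\}$ is therefore admissible, and so contained in $D$. This is a contradiction. Saturation and $s<1$ exclude $I=\R$. Hence $I$ is a half-line. The limits of $u_\infty$ and $v_\infty$ as $y\to\pm\infty$ solve $-w''=f(w)$ in $I$, vanish at the endpoint, and tend to $1$ at infinity by saturation. There is only one such $w$, since $|w'|^2=2F(1)$ at the endpoint. By monotonicity in $y$, $u_\infty=v_\infty=w$ in $D$.

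Passing to a further subsequence, let $v_*$ be the limit of the translates of $v$ centered at $(x_n+\xi,h_v(x_n+\xi,s))$. As $h_v\le h_u$, we have $v_*\le v_\infty=u_\infty$ near $0$, with equality at $0$. So $\nabla v_*(0)=\nabla u_\infty(0)$, which proves \eqref{claim}.

By \eqref{L2}, a subsequence of $(\kappa X_1)(x_n+\cdot,\cdot)$ converges weakly in $L^2((-1,1)\times(0,1))$ to some $Y$. For a.e.\ $\xi$ we have $\int_0^1Y(\xi,s)\,ds=J(+\infty)$, and by \eqref{claim}, $Y=0$ for $s>M|\xi|$. The Cauchy--Schwarz inequality gives
\[
 \frac{J(+\infty)^2}{M|\xi|}\le\int_0^1Y(\xi,s)^2\,ds .
\]
The right side is integrable in $\xi$, so $J(+\infty)=0$. By symmetry $J(-\infty)=0$. Now \eqref{dissipation} gives $P_u=P_v$, so $k$ is constant. Letting $s\to0$ shows that $k=0$, that is, $u=v$.
\end{proof}

\section{Uniqueness for \texorpdfstring{$d\ge3$}{d>=3}}\label{sec3}

In this section we deduce Theorems~\ref{thm1}(ii) and~\ref{thm2}(i) from a single inequality.

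Let $\Omega$ be regular and let $q$ be nonincreasing. Small multiples of the principal eigenfunction of a large ball have negative energy, so by Proposition~\ref{extremal} all solutions lie between $u:=\underline u$ and $v:=\overline u$. Fix $\lambda>1$ and $\tau>0$. It suffices to prove that $v\le\lambda u^\tau$. Define
\[
 \sigma:=\min\bigl\{1,(\lambda u^\tau/v)^{1/2}\bigr\}\ \text{ in }\Omega,\qquad\sigma:=1\ \text{ in }\Omega^c,\qquad\Sigma:=\inf_{t\ge0}\sigma^t .
\]
We must show that $\Sigma\equiv1$. Note that $u^\tau>0=v$ on $\partial\Omega$, and that $\lambda u^\tau>1$ for large $y$, locally uniformly in $x'$. Hence, for every ball $B'\subset\R^{d-1}$,
\begin{equation}\label{compact}
 \{\sigma<1\}\cap(B'\times\R)\Subset\Omega.
\end{equation}
On $B'\times\R$ the function $\Sigma$ is thus Lipschitz, bounded away from zero, nondecreasing in $y$, and equal to $1$ for large $y$. The measure $dm:=2\Sigma\Sigma_y\,dx$ satisfies
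\begin{equation}\label{projection}
 \int\phi(x')\,dm\le\int_{\R^{d-1}}\phi\,dx'\qquad\text{for all measurable }\phi\ge0.
\end{equation}

\begin{lem}\label{key}
Let $g(s):=q(s/\lambda)-q(s)\ge0$. For every $\chi\in C_c^1(\R^{d-1})$,
\[
 \int\chi^2v^2\bigl(|\nabla\log\Sigma|^2+g(v)\bigr)\,dm\le4\int|\nabla\chi|^2v^2\,dm .
\]
\end{lem}

\begin{proof}
In $\{\sigma<1\}$ we have $u^\tau<v/\lambda$, and so
\[
 -\diver(v^2\nabla\sigma^2)=\lambda u^\tau v\bigl(q(u^\tau)-q(v)\bigr)\ge v^2\sigma^2g(v).
\]
By Kato's inequality it follows that, in $\R^d$,
\[
 -\Delta\sigma\ge\omega:=\one_{\{\sigma<1\}}\Bigl(\frac{2\nabla v\cdot\nabla\sigma}v+\frac{|\nabla\sigma|^2}\sigma+\frac{\sigma g(v)}2\Bigr).
\]
By \eqref{compact}, $\omega$ is bounded on each cylinder $B'\times\R$.

We next transfer this inequality to $\Sigma$. Enumerate the nonnegative rationals as $t_1=0,t_2,\dots$, and put $\Sigma_k:=\min_{i\le k}\sigma^{t_i}$. Kato's inequality gives $-\Delta\Sigma_k\ge\omega_k$, where $\omega_k(x):=\omega(x+t_ie_d)$ and $i$ is the first index attaining the minimum at $x$. By Fatou's lemma, $-\Delta\Sigma\ge\omega_*:=\liminf_k\omega_k$, and $\omega_*$ is locally bounded. Suppose that $\Sigma$ is differentiable at $x$ and $\Sigma_y(x)>0$. Then $\sigma^t(x)\ge\Sigma^t(x)>\Sigma(x)$ for $t>0$, so the infimum defining $\Sigma(x)$ is attained at $t=0$ and nowhere else. Consequently
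\begin{equation}\label{contact}
 \Sigma=\sigma<1,\qquad\nabla\Sigma=\nabla\sigma,\qquad\omega_*=\omega\qquad\text{a.e. in }\{\Sigma_y>0\}.
\end{equation}

Let $0\le\psi\in C_c^1(\R^d)$. Mollify $-\Delta\Sigma\ge\omega_*$, multiply by $\psi$ times the mollification of $\Sigma_y\ge0$, and integrate by parts. In the limit we obtain
\begin{equation}\label{rellich}
 \int\psi\,\omega_*\Sigma_y\le\int\Sigma_y\nabla\psi\cdot\nabla\Sigma-\frac12\int\psi_y|\nabla\Sigma|^2 .
\end{equation}
Let $\supp\chi\subset B'$ and take $\psi=\chi(x')^2\Phi(v)\zeta(y)$. Here $\Phi$ is smooth, nondecreasing and zero near $0$, with $\Phi(v)=v^2$ near the set in \eqref{compact}. The cutoff $\zeta$ vanishes for large $y$ and equals $1$ up to a height above which $\Sigma=1$ in $B'\times\R$. Since $v_y\ge0$, the last integral in \eqref{rellich} is nonnegative. By \eqref{contact}, the terms containing $\nabla v$ cancel in the other two. There remains
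\[
 \int\chi^2v^2\Bigl(|\nabla\log\Sigma|^2+\frac{g(v)}2\Bigr)dm\le2\int\chi v^2\,\nabla\chi\cdot\nabla\log\Sigma\,dm,
\]
and Young's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm1}(ii) and~\ref{thm2}(i)]
Take logarithmic cutoffs $0\le\xi_R\in C_c^\infty(\R^{d-1})$, equal to $1$ for $|x'|\le R$, with $\int|\nabla\xi_R|^{d-1}dx'\to0$ as $R\to\infty$.

If $d=3$, Lemma~\ref{key} with $\chi=\xi_R$ and \eqref{projection} give $\int v^2|\nabla\log\Sigma|^2dm=0$. So $\Sigma_y=0$ a.e., and $\Sigma\equiv1$.

Under the assumptions of Theorem~\ref{thm2}(i), $g>0$ on $(0,1]$ and $g(s)\sim A(1-\lambda^{1-p})s^{p-1}$ as $s\to0$. Hence $g(s)\ge cs^\alpha$ on $(0,1]$, where $\alpha:=4/(d-3)$. Lemma~\ref{key} with $\chi=\xi_R^{(d-1)/2}$ and H\"older's inequality give
\[
 I_R:=\int\xi_R^{d-1}v^{2+\alpha}dm\le C\int|\nabla\xi_R|^2\xi_R^{d-3}v^2dm
 \le CI_R^{\frac{d-3}{d-1}}\Bigl(\int|\nabla\xi_R|^{d-1}dm\Bigr)^{\frac2{d-1}}.
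\]
By \eqref{projection}, $I_R\to0$. Thus $m=0$, and again $\Sigma\equiv1$. In both cases we conclude by letting $\lambda\to1$ and $\tau\to0$.
\end{proof}

\section{Nonuniqueness for \texorpdfstring{$d\ge3$}{d>=3}}\label{sec4}

Here we prove Theorems~\ref{thm1}(iii) and~\ref{thm2}(ii). A dilation of space replaces $f$ by $\varepsilon^2f$, so we are free to make this replacement. By the first lemma, it is enough to separate $\underline u$ from $\overline u$.

\begin{lem}\label{continuum}
Let $\Omega$ be regular. If $\underline u(x_0)<c<\overline u(x_0)$, then \eqref{main} has a solution with $u(x_0)=c$.
\end{lem}

\begin{proof}
Take $R$ large and then $H$ large, and let $G:=\Omega\cap\{|x'|<R,\ y<H\}$. For $\tau\ge0$, prescribe on $\partial G$ the values $\max\{\overline u^{-\tau},(y-H+1)_+\}$. They are continuous, nondecreasing in $y$, zero on the bottom and one on the top. Monotone iteration gives a solution $w_{\tau,H}$ of the equation in $G$ with these data and with values in $(0,1)$. If $w,\tilde w$ are two such solutions and $t>0$, then $w^t\ge\tilde w$ on the boundary of each component of $G\cap(G-te_d)$, strictly on part of its top. The sliding method \cite{BN} gives $w\ge\tilde w$. So $w_{\tau,H}$ is unique, and hence continuous in $\tau$. Uniqueness also gives $w_{0,H}\ge\overline u$.

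For large $\tau$ the data reduce to $(y-H+1)_+$. As $H\to\infty$, a subsequence of the corresponding solutions converges to a nonnegative solution $w$ in $\Omega\cap\{|x'|<R\}$ with zero boundary values. Vertical translations and the strong maximum principle show that $\sup w<1$. So $w<\underline u$ for large $y$, and sliding $\underline u^t$ from large $t$ to $t=0$ gives $w\le\underline u$. Therefore $w_{\tau,H}(x_0)=c$ for some arbitrarily large $H$ and some $\tau$. Let $R,H\to\infty$ along a subsequence. Barriers preserve the boundary condition, and the limit is the required solution.
\end{proof}

Let $n\ge2$ and $Q_j:=j+[-\frac12,\frac12]^n$ for $j\in\Z^n$. A \emph{perforated domain} is a set $D=\R^n\setminus\bigcup_jO_j$, where
\[
 O_j=\{j+r\omega:|\omega|=1,\ 0\le r\le r_j(\omega)\},
\]
the functions $r_j$ are bounded in $C^k(S^{n-1})$ for every $k$, and $0<c\le r_j\le\frac18$.

\begin{lem}\label{epigraph}
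Given a perforated domain and positive numbers $H_j,\delta_j$, there is $\varphi\in C^\infty(\R^n)$ with uniformly smooth epigraph such that
\[
 \varphi>H_j\ \text{ on }O_j,\qquad\varphi<-H_j\ \text{ on }\{x'\in Q_j:\dist(x',O_j)\ge\delta_j\}.
\]
\end{lem}

\begin{proof}
Let $\tau:=\frac12\inf_{j,\omega}r_j(\omega)$; we may assume that $\delta_j\le\tau/4$. For $a\ge2$ and $0<\delta\le\tau/4$, join the rays $(-\infty,0]\times\{a\}$ and $[\delta,\infty)\times\{0\}$ by a segment, and round off the two corners within discs of radius $\tau/2$. The turning angles are less than $\pi/2$, so the curvature and its derivatives can be bounded independently of $a$ and $\delta$. We obtain the graph of a smooth nonincreasing function $\Gamma_{a,\delta}$, equal to $a$ on $(-\infty,-\tau]$ and to $0$ on $[\tau,\infty)$, with $\Gamma_{a,\delta}(0)\ge a-1$ and $\Gamma_{a,\delta}(\delta)\le1$.

Put $N_j(j+r\omega):=r-r_j(\omega)$. Let $N$ be a mollification of $|x'|_\infty$ that differs from it by at most $\tau$. By convexity, $|\nabla N|\ge c$ where $|x'|_\infty\ge\frac14$. Set
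\[
 \varphi:=-b+\sum_{k\ge0}\bigl[\Gamma_{b_k,\tau/4}(N-k-\tfrac12)-b_k\bigr]+\sum_{j\in\Z^n}\Gamma_{a_j,\delta_j}(N_j).
\]
The sums are locally finite. Choosing first $b$ and the $b_k$ large, and then the $a_j$, gives the two inequalities. The layers $\{|N-k-\frac12|\le\tau\}$ and $\{|N_j|\le\tau\}$ are uniformly separated, and $\varphi$ is locally constant outside them. Near each layer, $N$ or $N_j$ is one of a system of local coordinates with uniform bounds. In these coordinates the graph of $\varphi$ is the product of one of the above curves with $\R^{n-1}$. This proves uniform smoothness.
\end{proof}

Let $Y:=(-\frac12,\frac12)^2$. For $0<r\le\frac18$, let $\mathcal M_r$ be the set of minimizers of $E(\cdot;Y)$ among the functions in $H^1(Y)$ that vanish on $B_r$. It is nonempty and compact, and its elements take values in $[0,1]$. As in \cite{Mo}, the maximum and the minimum of two minimizers are minimizers, so $\mathcal M_r$ is totally ordered by the strong maximum principle. Each minimizer is therefore even in both variables. Its periodic extension is Lipschitz and solves the equation in $D_r:=\R^2\setminus\bigcup_{j\in\Z^2}\overline{B_r(j)}$, and distinct minimizers are strictly ordered in $D_r$.

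\begin{lem}\label{cell}
Suppose that $q$ fails to be nonincreasing. After replacing $f$ by $\varepsilon^2f$ for a suitable $\varepsilon>0$, there are $r$ and elements $a<b$ of $\mathcal M_r$ with no element of $\mathcal M_r$ between them.
\end{lem}

\begin{proof}
The function $t\mapsto F(\sqrt t)$ has derivative $q(\sqrt t)/2$, so it is not concave on $(0,1)$. Hence there is $s\in(0,1)$ for which no $\ell\in\R$ satisfies
\begin{equation}\label{support}
 \ell s^2-F(s)\le\ell t^2-F(t)\qquad\text{for all }t\in[0,1].
\end{equation}
Minimizers for $\varepsilon^2f$ satisfy $\int_Y|\nabla w|^2\le2\varepsilon^2F(1)$. We claim that for small $\varepsilon$ no minimizer has mean $s$, whatever $r$ is. Otherwise, along a sequence $\varepsilon\to0$, we have $w\to s$ in $L^2(Y)$ and $\frac12\varepsilon^{-2}\int_Y|\nabla w|^2\to\ell s^2$ for some $\ell$. Comparing $w$ with $(t/s)w$ then gives \eqref{support}.

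Fix such an $\varepsilon$, so small that all minimizers for $r=\frac18$ have mean less than $s$; this is possible by Poincar\'e's inequality. As $r\to0$ the minimal energy tends to $-\varepsilon^2F(1)$, because points have zero capacity, so the means tend to $1$. A change of variables shows that the minimal energy is continuous in $r$. Hence the set of $r$ admitting a minimizer of mean at most $s$ is closed in $(0,\frac18]$, and so is the set admitting one of mean at least $s$. By connectedness some $r$ belongs to both. Let $a$ be the largest element of $\mathcal M_r$ with mean below $s$, and $b$ the smallest with mean above $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}(iii)]
It suffices to treat $d=3$ and then add dummy variables. Take $r,a,b$ from Lemma~\ref{cell}. Regard $a,b$ as periodic functions on $\R^3$ independent of $y$, and put $E_0:=E(a;Y)\le0$. Let
\[
 \zeta:=\bigl(1-\dist(\cdot,\{|y|\ge|x'|^3\})\bigr)_+,\qquad\Omega^+:=(D_r\times\R)\cup\{\zeta>0\}.
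\]
We study two obstacle problems in $H^1_{\rm loc}(\R^3)$ at once:
\[
 \begin{array}{llll}
 \text{(A)}&\phi:=a,&\phi^*:=\max\{a,\zeta\},&\mathcal K:=\{\phi^*\le w\le\one_{\Omega^+}\};\\[2pt]
 \text{(B)}&\phi:=b,&\phi^*:=(b-\zeta-e^{-|x'|})_+,&\mathcal K:=\{0\le w\le\phi^*\}.
 \end{array}
\]
Let $C_z$ be the unit cube centered at $z\in\Z^3$, write $\norm{\cdot}_z$ for the norm of $H^1(C_z)$, and put $Z_R:=\{z\in\Z^3:|z|_\infty\le R\}$. Call $C_z$ \emph{ordinary} if $\zeta=0$ on it. Set $\iota_z:=0$ for ordinary cubes and $\iota_z:=1$ for the others. Testing the equation of $b$ with $\min\{b,t\}$ gives $\int_{Y\cap\{b<t\}}|\nabla b|^2\le Ct$. Hence, in both problems,
\begin{equation}\label{defect}
 \sum_{z\in Z_R}\bigl(\iota_z+\norm{\phi^*-\phi}_z^2\bigr)\le CR^{5/3}\qquad\text{for }R\ge1.
\end{equation}

We first estimate the energy of $w\in\mathcal K$ in a single cube. Put
\[
 \mathcal E_z(w):=E(w;C_z)-E_0+(1+F(1))\iota_z .
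\]
Then $\mathcal E_z(w)\ge\iota_z$, as one sees on ordinary cubes by horizontal slicing. Since $\phi$ is a critical point and $f$ is Lipschitz,
\begin{equation}\label{cube1}
 \mathcal E_z(w)\le C\bigl(\norm{w-\phi}_z^2+\iota_z\bigr),\qquad\norm{w-\phi}_z^2\le C\bigl(1+\mathcal E_z(w)\bigr).
\end{equation}
Let $\gamma:=\frac13\int_Y(b-a)$. Call a cube \emph{good} if it is ordinary and $\int_{C_z}|w-\phi|\le\gamma$, and \emph{bad} otherwise. Consider a sequence of functions and ordinary cubes with $\mathcal E_z(w)\to0$. After translation, a subsequence converges weakly in $H^1$ to an element of $\mathcal M_r$, and the convergence is strong because the energies converge. The limit is at least $a$ in (A) and at most $b$ in (B). So it either equals $\phi$, or is at $L^1$ distance at least $3\gamma$ from $\phi$ and has a different trace on every face. It follows that, for each $\delta>0$,
\begin{equation}\label{cube2}
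 \norm{w-\phi}_z^2\le\delta+C_\delta\,\mathcal E_z(w)\qquad\text{on good cubes},
\end{equation}
and that $\mathcal E_z(w)+\mathcal E_{z'}(w)\ge c>0$ whenever a good and a bad cube share a face.

We next prove a density estimate. For $N$ a large power of $2$, let $w_N$ minimize $\sum_{Z_N}\mathcal E_z$ among the $w\in\mathcal K$ that equal $\phi^*$ outside $\bigcup_{Z_N}C_z$. Let $\mathcal E(R):=\sum_{Z_R}\mathcal E_z(w_N)$, and let $\mathcal N(R)$ count the bad cubes of $w_N$ in $Z_R$. The relative isoperimetric inequality, applied to the union of these cubes, gives
\begin{equation}\label{iso}
 \mathcal N(R)\le C_1\mathcal E(R)^{3/2}\qquad\text{if }\mathcal N(R)\le\tfrac12\#Z_R .
\end{equation}
For integers $R<\rho\le2R\le N$, compare $w_N$ with $\phi^*+\eta(w_N-\phi^*)\in\mathcal K$, where the $1$-Lipschitz cutoff $\eta$ is $0$ on the cubes of $Z_{\rho-1}$ and $1$ outside those of $Z_\rho$. By \eqref{defect} and \eqref{cube1},
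\[
 \mathcal E(R)\le CR^{5/3}+C\sum_{|z|_\infty=\rho}\norm{w_N-\phi}_z^2 .
\]
Averaging over $\rho$ and using \eqref{cube1} and \eqref{cube2}, we get
\begin{equation}\label{iteration}
 \mathcal E(R)\le C_2\Bigl(R^{5/3}+\delta R^2+\frac{\mathcal N(2R)}R\Bigr)+C'_\delta\frac{\mathcal E(2R)}R .
\end{equation}
Fix $\theta>0$ with $8C_1\theta^{3/2}\le\min\{1,\theta/(4C_2)\}$, put $\delta:=\theta/(4C_2)$, and consider the statement
\begin{equation}\label{density}
 \mathcal E(R)\le\theta R^2,\qquad\mathcal N(R)\le C_1\theta^{3/2}R^3 .
\end{equation}
There is a power of two $R_0$, independent of $N$, such that \eqref{density} passes from $2R$ to $R$ whenever $R_0\le R\le N/2$. Indeed, \eqref{iteration} gives the first inequality, and \eqref{iso} applies because $\mathcal N(R)\le\mathcal N(2R)\le R^3$. Comparison with $\phi^*$ gives $\mathcal E(2N)\le CN^{5/3}$, and \eqref{defect} gives $\mathcal N(2N)\le\#Z_N+CN^{5/3}$. So $\mathcal N(2N)\le CN^{5/2}$ by \eqref{iso}, and \eqref{density} holds for $R=N$ when $N$ is large. Thus \eqref{density} holds for all powers of two in $[R_0,N]$.

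We finally let $N\to\infty$. Fewer than half of the cubes of $Z_{R_0}$ are bad in either problem, so along a subsequence one fixed cube $C_z$ is good in both. By \eqref{density} and \eqref{cube1}, we may assume that $w_N$ converges weakly in $H^1_{\rm loc}$, to $\overline w$ in (A) and to $\underline w$ in (B). Then
\begin{equation}\label{gap}
 \int_{C_z}(\underline w-\overline w)\ge\gamma>0.
\end{equation}
The variations $\min\{w_N+t\psi,1\}$ in (A) and $(w_N-t\psi)_+$ in (B), with test functions $\psi\ge0$, show that $-\Delta\overline w\ge f(\overline w)$ in $\Omega^+$ and $-\Delta\underline w\le f(\underline w)$ in $\R^3$. Also $\overline w=1$ for $y\ge|x'|^3$. In $Q_j\times\R$, the function $\underline w$ vanishes if $|y|\ge H_j:=\max_{Q_j}|x'|^3$, or if $x'$ is within some distance $\delta_j>0$ of the hole. Lemma~\ref{epigraph} provides a uniformly smooth epigraph with $\supp\underline w\subset\Omega\subset\Omega^+$. By Proposition~\ref{extremal}, $\underline u\le\overline w$ and $\underline w\le\overline u$. So $\underline u\ne\overline u$ by \eqref{gap}, and Lemma~\ref{continuum} applies.
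\end{proof}

For the second construction we recall a fact from criticality theory \cite{PT,Pi}. Let $D$ be a domain, and suppose that $\int(|\nabla\phi|^2-\mu\phi^2)\ge\int W\phi^2$ for all $\phi\in C_c^\infty(D)$, where $W\ge0$ is bounded below by a positive constant on some ball. Then $-\Delta-\mu$ is \emph{subcritical} in $D$: it has a symmetric minimal positive Green function $G$. If $h>0$ solves $(\Delta+\mu)h=0$ in $D$, then $G(x,\cdot)\le C_xh$ outside a neighborhood of $x$. We write $\langle x\rangle:=(1+|x|^2)^{1/2}$.

\begin{lem}\label{helmholtz}
Let $n\ge3$ and $0<\beta<(n-2)/2$. For all small $\mu>0$ there are a perforated domain $D\subset\R^n$, in which $-\Delta-\mu$ is subcritical, and $h\in C^\infty(\overline D)$ such that
\[
 (\Delta+\mu)h=0\ \text{ and }\ 0<h\le C\langle x\rangle^{-\beta}\ \text{ in }D,\qquad h=0\ \text{ on }\partial D .
\]
\end{lem}

\begin{proof}
Let $\psi_0$ be the convolution of $\langle x\rangle^{-\beta}$ with a nonzero nonnegative Schwartz function whose Fourier transform is supported in $B_1$. Then $\psi_0$ is comparable to $\langle x\rangle^{-\beta}$, and $|\partial^\alpha\psi_0|\le C_\alpha\psi_0$. For $0<\mu\le\frac12$ put
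\[
 \psi(x):=\psi_0(\mu x),\qquad m:=(\Delta+\mu)\psi=\mu(1+O(\mu))\psi .
\]
Take a radial $\theta\in C_c^\infty(B_2)$ equal to $1$ on $B_1$, and define $K$ by $\widehat K(\xi)=(1-\theta(\xi))/(|\xi|^2-\mu)$. Then $-(\Delta+\mu)K=\delta_0-\check\theta$. Uniformly in $\mu$, the symbol $\widehat K$ equals $|\xi|^{-2}$ for large $\xi$ up to a symbol of order $-4$. Hence, uniformly in $\mu$, the kernel $K$ is smooth away from $0$, decreases rapidly with all its derivatives, and satisfies $K\sim c_n|x|^{2-n}$ and $\partial_rK\sim-(n-2)c_n|x|^{1-n}$ as $x\to0$. Define
\[
 h:=\psi-\sum_{j\in\Z^n}m(j)K(\cdot-j).
\]
The spectrum of $m$ lies in $\overline{B_{1/2}}$, so Poisson summation gives $\sum_jm(j)\check\theta(x-j)=(m*\check\theta)(x)=m(x)$. Therefore $(\Delta+\mu)h=0$ in $\R^n\setminus\Z^n$.

Since $\psi(i)\le C\langle i-j\rangle^\beta\psi(j)$, we have for $x\in Q_0\setminus\{0\}$
\[
 \frac{h(j+x)}{\psi(j)}=1-\frac{m(j)}{\psi(j)}K(x)+\varrho_j(x),\qquad\norm{\varrho_j}_{C^k(Q_0)}\le C_k\mu .
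\]
Fix a small $r_0\le\frac18$, independent of $\mu$ and $j$. For small $\mu$, the right side has radial derivative at least $c\mu|x|^{1-n}$ in $B_{r_0}$, tends to $-\infty$ at $0$, exceeds $\frac12$ outside $B_{r_0}$, and is at most $2$. Its zero on each ray lies at distance comparable to $\mu^{1/(n-2)}$. By the implicit function theorem, $D:=\{h>0\}$ is a perforated domain. Moreover $h\le C\psi$ in $D$, and $h\ge c\psi$ in $D':=\R^n\setminus\bigcup_jB_{1/8}(j)$.

It remains to prove subcriticality. Given $\phi\in C_c^\infty(D)$, let $\xi$ equal $\phi/h$ on $D'$ and its harmonic extension in each $B_{1/8}(j)$. The Dirichlet integral of $\xi$ in this ball is controlled by that in $B_{1/4}(j)\setminus B_{1/8}(j)$. Hence
\[
 \int_D\bigl(|\nabla\phi|^2-\mu\phi^2\bigr)=\int_Dh^2\Bigl|\nabla\frac\phi h\Bigr|^2
 \ge c\int_{\R^n}\frac{|\nabla\xi|^2}{\langle x\rangle^{2\beta}}
 \ge c\int_{\R^n}\frac{\xi^2}{\langle x\rangle^{2\beta+2}}\ge c\int_{D'}\frac{\phi^2}{\langle x\rangle^2}.
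\]
The Hardy inequality used here follows from $\diver(x\langle x\rangle^{-2\beta-2})\ge(n-2\beta-2)\langle x\rangle^{-2\beta-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}(ii)]
By Theorem~\ref{thm1}(iii) we may assume that $q$ is nonincreasing. Then $\mu>0$ and, for some $A>0$,
\begin{equation}\label{twosided}
 \mu s-As^p\le f(s)\le\mu s\qquad\text{for }0\le s\le1.
\end{equation}
After a dilation, $\mu$ is as small as we wish. Let $n:=d-1$. The assumption $p>p_d$ allows us to choose $\beta$ with $\frac n{p+1}<\beta<\frac{n-2}2$. Take $D$ and $h$ from Lemma~\ref{helmholtz}, and let $G$ also denote the Green operator. Since $h\in L^{p+1}(D)$, the potential $G[h^p]$ is finite. Fix $x_0=(x_0',0)$ with $x_0'\in D$. Choose $\varepsilon>0$ so small that $\varepsilon h\le1$ and that $w:=\varepsilon h-A\varepsilon^pG[h^p]$ satisfies $2\delta:=w(x_0')>0$.

Let $\mathbb G$ be the minimal Green operator of $-\Delta-\mu$ in $D\times\R$. By comparison on an exhaustion, it exists and satisfies $\mathbb G[g]\le G[g_0]$ whenever $0\le g(x',y)\le g_0(x')$. Take a locally finite family $0\le\chi_j\in C_c^\infty(\R^n)$ with $\chi_j=1$ on $Q_j$. Take smooth functions $\zeta_j:\R\to[\varepsilon_j,1]$ with $|\zeta_j''|\le C$, equal to $\varepsilon_j$ for $|y|\le H_j-1$ and to $1$ for $|y|\ge H_j$. Put
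\[
 \Psi_j:=\chi_j\zeta_j+\mathbb G\bigl[\,|(\Delta+\mu)(\chi_j\zeta_j)|\,\bigr].
\]
By dominated convergence, $\Psi_j(x_0)\to0$ as $\varepsilon_j\to0$ and $H_j\to\infty$. Choose $\varepsilon_j>0$ and $H_j$ so that $\Psi:=\sum_j\Psi_j$ satisfies $\Psi(x_0)<\delta$. The function $\Psi-\sum_j\chi_j\zeta_j$ is the potential of a locally bounded function and is finite at $x_0$. By Harnack's inequality it is finite everywhere, and so $\Psi\in C^1(D\times\R)$. We have $-\Delta\Psi\ge\mu\Psi$. Over $Q_j\cap D$ we have $\Psi\ge\varepsilon_j$, and $\Psi\ge1$ for $|y|\ge H_j$.

In $D\times\R$ define
\[
 \overline w:=\min\{1,\Psi\},\qquad\underline w:=(w-\Psi)_+ .
\]
Extend $\overline w$ by $1$ to the sets $O_j\times(H_j,\infty)$, and extend $\underline w$ by zero to $\R^d$. Over $Q_j$, the function $\underline w$ vanishes if $|y|\ge H_j$ or $\varepsilon h\le\varepsilon_j$. Lemma~\ref{epigraph} therefore gives a uniformly smooth epigraph $\Omega$ which contains $\supp\underline w$ and on which $\overline w$ is defined. By \eqref{twosided} and Kato's inequality, $\overline w$ is an upper solution, and it equals $1$ on arbitrarily large balls of $\Omega$. Where $\underline w>0$ we have
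\[
 -\Delta\underline w\le\mu\underline w-A(\varepsilon h)^p\le\mu\underline w-A\underline w^p\le f(\underline w),
\]
so $\underline w$ is a lower solution. Proposition~\ref{extremal} yields
\[
 \underline u(x_0)\le\overline w(x_0)<\delta<\underline w(x_0)\le\overline u(x_0),
\]
and Lemma~\ref{continuum} gives a continuum of solutions.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BCN} H. Berestycki, L. Caffarelli and L. Nirenberg, Monotonicity for elliptic equations in unbounded Lipschitz domains, Comm. Pure Appl. Math. 50 (1997), 1089--1111.
\bibitem{BCNhalf} H. Berestycki, L. Caffarelli and L. Nirenberg, Further qualitative properties for elliptic equations in unbounded domains, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 25 (1997), 69--94.
\bibitem{BG2025} H. Berestycki and C. Graham, The steady states of strong-KPP reactions in general domains, J. Eur. Math. Soc. (2025).
\bibitem{BG2026} H. Berestycki and C. Graham, A stable-compact method for qualitative properties of semilinear elliptic equations, Arch. Ration. Mech. Anal. (2026), arXiv:2309.16642.
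\bibitem{BGW} H. Berestycki, C. Graham and J. Wei, Uniqueness and multiplicity for semilinear elliptic problems in unbounded domains, arXiv:2502.16780.
\bibitem{BN} H. Berestycki and L. Nirenberg, On the method of moving planes and the sliding method, Bol. Soc. Brasil. Mat. 22 (1991), 1--37.
\bibitem{BFS} N. Beuvin, A. Farina and B. Sciunzi, Monotonicity for solutions to semilinear problems in epigraphs, arXiv:2502.04805.
\bibitem{BO} H. Brezis and L. Oswald, Remarks on sublinear elliptic equations, Nonlinear Anal. 10 (1986), 55--64.
\bibitem{BP} H. Brezis and A. C. Ponce, Kato's inequality when $\Delta u$ is a measure, C. R. Math. Acad. Sci. Paris 338 (2004), 599--604.
\bibitem{CC} L. Caffarelli and A. C\'ordoba, Uniform convergence of a singular perturbation problem, Comm. Pure Appl. Math. 48 (1995), 1--12.
\bibitem{CM} D. Cioranescu and F. Murat, A strange term coming from nowhere, in Topics in the Mathematical Modelling of Composite Materials, Birkh\"auser, 1997, 45--93.
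\bibitem{DS} L. Damascelli and B. Sciunzi, Monotonicity of the solutions of some quasilinear elliptic equations in the half-plane, and applications, Differential Integral Equations 23 (2010), 419--434.
\bibitem{EL} M. J. Esteban and P.-L. Lions, Existence and nonexistence results for semilinear elliptic problems in unbounded domains, Proc. Roy. Soc. Edinburgh Sect. A 93 (1982), 1--14.
\bibitem{Ji} W. Ji, Uniqueness and nonuniqueness of positive bounded solutions for semilinear Dirichlet problems in epigraphs, arXiv:2611.40641.
\bibitem{Mo} J. Moser, Minimal solutions of variational problems on a torus, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 3 (1986), 229--272.
\bibitem{PT} Y. Pinchover and K. Tintarev, A ground state alternative for singular Schr\"odinger operators, J. Funct. Anal. 230 (2006), 65--77.
\bibitem{Pi} R. G. Pinsky, Positive Harmonic Functions and Diffusion, Cambridge University Press, 1995.
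\bibitem{RT} L. Rossi and O. Tough, Sharp dimension threshold for unique FKPP steady states and BBM recurrence, arXiv:2610.17121.
\bibitem{St} M. Struwe, Variational Methods, 4th ed., Springer, 2008.
\end{thebibliography}
\end{document}
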